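\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,parskip}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ques}[equation]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\ii}{\boldsymbol{i}}
\newcommand{\jj}{\boldsymbol{j}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\underline{\dim}}
\newcommand{\ud}{\overline{\dim}}

\title{Exact dimensionality in the $C^1$ category:\\ counterexamples, sharp regularity, and split binomial sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Barreira, Pesin and Schmeling proved the Eckmann--Ruelle conjecture: ergodic hyperbolic measures of $C^{1+\alpha}$ diffeomorphisms are exact dimensional. We show that this is false for $C^1$ diffeomorphisms in every dimension at least two. In dimension at least three we determine exactly how much regularity is needed: a modulus of continuity for the derivative forces exact dimensionality if and only if it is H\"older. On surfaces our counterexample preserves area and violates Young's dimension formula. We also construct strongly separated $C^1$ iterated function systems in the plane whose stationary measures are not exact dimensional, answering a question of Baker, Banaji, Feng, Lai and Xiong. The mechanism is a pair of diagonal matrices with exchanged entries, together with an estimate for the smaller part of a split binomial sum.
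\end{abstract}

\section{Introduction and summary of results}

A measure is exact dimensional if its local dimension exists and is constant almost everywhere. In that case its Hausdorff, packing and information dimensions agree \cite{Young}. The Eckmann--Ruelle conjecture \cite{ER} asserts that ergodic hyperbolic measures of smooth dynamical systems have this property. Following work of Young \cite{Young} and Ledrappier--Young \cite{LY}, it was proved for $C^{1+\alpha}$ diffeomorphisms by Barreira, Pesin and Schmeling \cite{BPS}. The earlier counterexamples known to us either have a zero Lyapunov exponent \cite{LM,KS} or are not differentiable: that of Pesin and Weiss \cite{PW} is a H\"older homeomorphism, and the recent one of Baker, Banaji, Feng, Lai and Xiong \cite{BBFLX} is bi-Lipschitz. This paper deals with the range between Lipschitz and $C^{1+\alpha}$.

We begin with iterated function systems. Stationary measures are exact dimensional for conformal $C^1$ systems \cite{FH} and for affine systems \cite{BK,Feng}. The case of general differentiable contractions is listed as open in \cite[Section 1.5]{BBFLX}. A companion question there, on the existence of the box dimension, has just been answered using affine maps \cite{Box}, but by \cite{Feng} affine maps cannot help with this one. We construct strongly separated $C^1$ systems in the plane whose stationary measures have different lower and upper local dimensions almost everywhere, see Theorem \ref{bernoulli}. The derivatives can have modulus of continuity $(\log 1/t)^{-\gamma}$ with $\gamma$ as large as we please. If general ergodic measures are allowed, then every non-H\"older modulus admits a counterexample, see Theorem \ref{anymodulus}.

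We then turn to diffeomorphisms. In dimension at least three the systems above give horseshoes carrying measures which are not exact dimensional, see Theorem \ref{horseshoe}. The measure can be the measure of maximal entropy of the horseshoe, and it can be physical. It follows that the H\"older hypothesis of \cite{BPS} cannot be replaced by any weaker modulus of continuity, see Corollary \ref{sharp}. A separate construction gives an area-preserving $C^1$ counterexample on surfaces, see Theorem \ref{surface}.

The main idea comes from the work of Fraser, Lee, Morris and Yu on $L^q$-spectra \cite{FLMY}. They use the matrices $\operatorname{diag}(c,d)$ and $\operatorname{diag}(d,c)$, for which the longer side of a cylinder is decided by a split binomial sum, and show that the exponentially small part of the sum determines the answer. For us the small part consists of the words along which the normally weaker contraction is the stronger one. Theorem \ref{binomial} shows that such words occur often enough for a very small perturbation to move a whole cylinder from one axis to the other. Doing so at sparse scales makes the local dimension oscillate, while the derivative on the attractor never changes.

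Several other ingredients have a history. Exchanging Oseledets directions by small perturbations is the technique of Ma\~n\'e and Bochi \cite{Bochi}, and Bocker and Viana \cite{BV} applied it to cocycles built from such a pair of matrices. Building a Cantor set first and the maps afterwards is the approach of \cite{Bowen,BBFLX}. Pugh \cite{Pugh} and Bonatti--Crovisier--Shinohara \cite{BCS} showed that Pesin's stable manifold theorem fails in class $C^1$, and our surface example follows \cite{BCS} in passing to a limit of periodic orbits.

\section{Preliminaries and split binomial sums}

\begin{defn}[Local dimensions]
For a Borel probability measure $\mu$ and a point $x$ in its support, put
\[
\ld(\mu,x)=\liminf_{r\to0}\frac{\log\mu(B(x,r))}{\log r},\qquad
\ud(\mu,x)=\limsup_{r\to0}\frac{\log\mu(B(x,r))}{\log r},
\]
where $B(x,r)$ is the closed ball. We call $\mu$ \emph{exact dimensional} if both equal the same constant $\mu$-almost everywhere.
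\end{defn}

\begin{defn}[Modulus of continuity]
A \emph{modulus} is a continuous, concave, non-decreasing function $\omega:[0,\infty)\to[0,\infty)$ which vanishes only at $0$. It is \emph{H\"older} if $\omega(t)=O(t^\alpha)$ as $t\to0$ for some $\alpha>0$. A map $f$ is of class $C^{1,\omega}$ if it is $C^1$ and $\|Df(x)-Df(y)\|\le C\omega(\|x-y\|)$ for some constant $C$ (in local charts, if $f$ acts on a manifold).
\end{defn}

For $\gamma>0$ let $\omega_\gamma$ be the modulus which equals $(\log 1/t)^{-\gamma}$ for $0<t\le e^{-\gamma-1}$ and is constant from there on. It satisfies the Dini condition if $\gamma>1$.

Let $\I=\{1,\dots,m\}$ with $m\ge2$, and let $\I^*$ be the set of finite words, including the empty word $\emptyset$. We write $|w|$ for the length of a word, $[w]\subset\I^{\mathbb N}$ for its cylinder, $\ii|_n$ for the first $n$ letters of $\ii\in\I^{\mathbb N}$, $\sigma$ for the shift, and $h(\nu)$ for the entropy of a shift-invariant measure $\nu$.

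\begin{defn}[Stationary measure]
An \emph{iterated function system} (IFS) is a family $\{S_i\}_{i\in\I}$ of contractions of Euclidean space. Its \emph{coding map} is $\pi(\ii)=\lim_n S_{i_1}\circ\dots\circ S_{i_n}(0)$ and its \emph{attractor} is $F=\pi(\I^{\mathbb N})$. It is \emph{strongly separated} if the sets $S_i(F)$ are pairwise disjoint. If $\nu$ is the Bernoulli measure of a probability vector $(p_i)_{i\in\I}$ with positive entries, then the image $\pi\nu$ is the associated \emph{stationary measure}.
\end{defn}

The estimate we need is an off-centre version of \cite[Theorem 2.3]{FLMY}. As there, it is proved by isolating a largest term.

\begin{thm}\label{binomial}
Let $p\in(0,1)$ with $p\ne1/2$, and put $\theta=\min\{p/(1-p),(1-p)/p\}$. There is $C>0$ such that for every integer $b\ge1$ there is an integer $k\le Cb$ for which both
\[
\sum_{2i-k\ge b}\binom ki p^i(1-p)^{k-i}\qquad\text{and}\qquad\sum_{2i-k\le -b}\binom ki p^i(1-p)^{k-i}
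\]
are at least $\theta^b/(Cb)$.
\end{thm}

\begin{proof}
By symmetry assume $p>1/2$. Put $k=\lceil (b+2)/(2p-1)\rceil$ and let $i_0$ be the index of a largest term of the full binomial sum. This term is at least $1/(k+1)$. Since $|i_0-pk|\le1$, we have $b\le 2i_0-k\le b+5$, so the term belongs to the first sum. The term with index $k-i_0$ belongs to the second sum and is $\theta^{2i_0-k}$ times as large. Both sums are therefore at least $\theta^{b+5}/(k+1)$.
\end{proof}

\section{Diagonal systems and exact dimensionality}

The positive results for iterated function systems are as follows.

\begin{thm}[\cite{FH,Feng}]
If an IFS consists of conformal $C^1$ maps, or of affine maps, then $\pi\nu$ is exact dimensional for every ergodic measure $\nu$.
\end{thm}

After finding a bi-Lipschitz counterexample, the authors of \cite{BBFLX} raised the following problem.

\begin{ques}[{\cite[Section 1.5]{BBFLX}}]\label{question}
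Is every stationary measure of an IFS of differentiable contractions exact dimensional?
\end{ques}

We shall show that the answer is no. Throughout this section we fix $0<d<c\le 1/(40m^2)$ and a partition of $\I$ into non-empty sets $\I_+$ and $\I_-$, and we put
\[
A_i=\begin{pmatrix}c&0\\0&d\end{pmatrix}\quad(i\in\I_+),\qquad
A_i=\begin{pmatrix}d&0\\0&c\end{pmatrix}\quad(i\in\I_-).
\]
For a word $w$ write $A_w=A_{w_1}\cdots A_{w_{|w|}}=\operatorname{diag}(a_1(w),a_2(w))$. Let $\Delta(w)$ be the number of letters of $w$ in $\I_+$ minus the number in $\I_-$, so that
\[
a_1(w)/a_2(w)=(c/d)^{\Delta(w)}.
\]
For an ergodic measure $\nu$ put $p=p(\nu)=\nu\{\ii:i_1\in\I_+\}$ and
\[
\chi_1=-p\log c-(1-p)\log d,\qquad \chi_2=-p\log d-(1-p)\log c.
\]
Then $-\frac1n\log a_l(\ii|_n)\to\chi_l$ almost everywhere for $l=1,2$. We write $\chi_{\min}$ and $\chi_{\max}$ for the smaller and larger of these exponents. They are equal only when $p=1/2$.

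We give $\R^2$ the norm $\|x\|=|x_1|+|x_2|$, which is additive on the positive quadrant.

\subsection{Perturbing a diagonal system}

Fix a smooth function $\beta:\R^2\to[0,1]$ with $\beta(x)=1$ for $\|x\|\le1/4$ and $\beta(x)=0$ for $\|x\|\ge1/3$. Fix $\eps_*\in(0,1/2]$ with $m\eps_*\sup\|D\beta\|\le d/2$, and an integer $K$ with $2^{1-K}\le d$.

\begin{defn}[Schedule]
A \emph{schedule} consists of positive integers $\ell_j$ and positive numbers $\eps_*\ge\eps_1\ge\eps_2\ge\cdots$ tending to $0$ such that, with
\[
n_j=(j+2)\ell_j,\qquad N_j=Kn_j,\qquad N_0=0,
\]
we have $\ell_j>N_{j-1}$ for all $j\ge1$. Its \emph{windows} and \emph{heights} are
\[
W_j=\{j\ell_j+1,\dots,(j+1)\ell_j\},\qquad b_j=\left\lceil\frac{2\log(1/\eps_j)}{\log(c/d)}\right\rceil .
\]
A sequence $\ii$ is \emph{steerable} if for all large $j$ it has a subword $u$, occupying consecutive positions in $W_j$, with $\Delta(u)\ge b_j$ if $j$ is odd and $\Delta(u)\le-b_j$ if $j$ is even.
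\end{defn}

Fix a schedule, and write $\eps(n)=\eps_j$ for $N_{j-1}\le n<N_j$. We first attach a vector to each word. For odd $j$ define a map $\Gamma_j$ of $[0,\infty)^2\setminus\{0\}$ to itself by
\[
\Gamma_j(x_1,x_2)=\begin{cases}(x_1,0)&\text{if }x_2\le\eps_jx_1,\\ (\max\{x_1,\eps_jx_2\},x_2)&\text{otherwise.}\end{cases}
\]
For even $j$ use the same formula with the two coordinates exchanged. In both cases $\|\Gamma_j(x)-x\|\le\eps_j\|x\|$. Put
\[
v(\emptyset)=(1,1),\qquad v(iw)=\Gamma_j(A_iv(w))\quad\text{when }N_{j-1}<|iw|\le N_j.
\]
Then
\begin{equation}\label{smallv}
\|v(iw)-A_iv(w)\|\le\eps(|w|)\|A_iv(w)\|,\qquad \frac d2\le\frac{\|v(iw)\|}{\|v(w)\|}\le 2c.
\end{equation}

These vectors behave well when a letter is added on the left. To place cylinders inside one another we also need them to shrink when a letter is added on the right. This is achieved by summing over all extensions:
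\[
V(w)=\sum_{u\in\I^*}(10m)^{|u|}\,v(wu).
\]

\begin{lem}\label{vectors}
The series converges, and for all $w\in\I^*$ and $i\in\I$:
\begin{enumerate}
\item[(a)] $2(d/2)^{|w|}\le\|V(w)\|\le4(2c)^{|w|}$;
\item[(b)] $\|V(iw)-A_iV(w)\|\le\eps(|w|)\|A_iV(w)\|$;
\item[(c)] $\|V(wi)\|\le\|V(w)\|/(10m)$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{smallv} and the choice of $c$,
\begin{equation}\label{tail}
\sum_{|u|=k}(10m)^{|u|}\cdot2(2c)^{|u|}\le 2^{1-k}\qquad\text{and}\qquad \|v(wu)\|\le 2(2c)^{|w|+|u|}.
\end{equation}
This gives convergence and the upper bound in (a). The term $u=\emptyset$ gives the lower bound. For (b), apply \eqref{smallv} to each word $wu$, use $\eps(|wu|)\le\eps(|w|)$, and sum using the additivity of the norm. Part (c) follows from $V(w)=v(w)+10m\sum_iV(wi)$.
\end{proof}

Next we realise $V(w)$ as the displacement between neighbouring subcylinders of the cylinder $w$. Let $U=\{x:\|x\|<5m\}$.

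\begin{lem}\label{maps}
There is an IFS of $C^1$ diffeomorphisms $S_i(x)=A_ix+t_i+g_i(x)$ of $\R^2$ with the following properties.
\begin{enumerate}
\item[(a)] Each $g_i$ has compact support in $U$ and $\|Dg_i\|\le d/2$. The sets $S_i(\overline U)=A_i\overline U+t_i$ are pairwise disjoint subsets of $U$. In particular the IFS is strongly separated.
\item[(b)] $DS_i=A_i$ at every point of the attractor.
\item[(c)] If $w$ is the longest common prefix of $\ii\ne\jj$, then
\[
\tfrac34\|V(w)\|\le\|\pi(\ii)-\pi(\jj)\|\le m\|V(w)\|.
\]
\item[(d)] If $\omega$ is a modulus and $\eps_j=O\big(\omega((d/2)^{N_j})\big)$, then each $S_i$ is of class $C^{1,\omega}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $z(\emptyset)=0$ and $z(wi)=z(w)+iV(w)$, and define
\[
\pi(\ii)=\lim_{n\to\infty} z(\ii|_n)=\sum_{n\ge0}i_{n+1}V(\ii|_n).
\]
We will see that this is the coding map. By Lemma \ref{vectors}(c),
\begin{equation}\label{near}
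\|\pi(\ii)-z(wi)\|\le\tfrac19\|V(w)\|\qquad\text{for }\ii\in[wi],
\end{equation}
which gives the inequalities in (c).

Let $B_{wi}$ and $B'_{wi}$ be the closed balls with centre $z(wi)$ and radii $\|V(w)\|/3$ and $\|V(w)\|/4$. For fixed $w$ the balls $B_{wi}$, $i\in\I$, are disjoint. The ball $B_{wik}$ has radius at most $\|V(w)\|/60$ and its centre is within $\|V(w)\|/10$ of $z(wi)$, so it lies in $B'_{wi}$. Consequently the shells $B_{wi}\setminus B'_{wi}$ are pairwise disjoint. Moreover $\pi(\ii)$ lies in $B'_{wi}$ if $\ii\in[wi]$, by \eqref{near}, and lies outside $B_{wi}$ otherwise.

For $l\in\I$ put $t_l=lV(\emptyset)$ and
\[
g_l=\sum_{w\in\I^*}\sum_{i\in\I}g_{l,w,i},\qquad
g_{l,w,i}(x)=i\,\beta\!\left(\frac{x-z(wi)}{\|V(w)\|}\right)\big(V(lw)-A_lV(w)\big).
\]
Terms with the same value of $|w|$ have disjoint supports, so the series converges uniformly by Lemma \ref{vectors}(a). The derivative $Dg_{l,w,i}$ vanishes outside the shell $B_{wi}\setminus B'_{wi}$. By Lemma \ref{vectors}(b),
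\begin{equation}\label{deriv}
\|Dg_{l,w,i}\|\le m\,\eps(|w|)\sup\|D\beta\|,\qquad \|D^2g_{l,w,i}\|\le C\,\frac{\eps(|w|)}{\|V(w)\|}.
\end{equation}
Since the shells are disjoint and $\eps(n)\to0$, the series of derivatives converges uniformly too. Thus $g_l$ is $C^1$, with $\|Dg_l\|\le d/2$, and $Dg_l$ vanishes at every point $\pi(\ii)$. It follows that $S_l$ is a $C^1$ diffeomorphism with Lipschitz constant at most $2c$. Also
\[
S_l(\pi(\ii))=lV(\emptyset)+\sum_{n\ge0}i_{n+1}\Big(A_lV(\ii|_n)+V(l\,\ii|_n)-A_lV(\ii|_n)\Big)=\pi(l\ii).
\]
Hence $\pi$ is the coding map, and (b) and (c) are proved.

We have $2\le\|V(\emptyset)\|\le4$, so $g_l$ is supported in $\{\|x\|\le4m+4/3\}\subset U$. The diffeomorphism $\mathrm{id}+A_l^{-1}g_l$ therefore preserves $\overline U$, and $S_l(\overline U)=A_l\overline U+t_l$. This set lies within $5mc\le1/16$ of $lV(\emptyset)$, which proves (a).

For (d), let $r=\|V(w)\|$. Lemma \ref{vectors}(a) and the hypothesis give $\eps(|w|)\le C\omega(r)$. By \eqref{deriv} and the concavity of $\omega$,
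\[
\|Dg_{l,w,i}(x)-Dg_{l,w,i}(y)\|\le C\omega(r)\min\{1,\|x-y\|/r\}\le C\omega(\|x-y\|),
\]
with constants independent of $w$ and $i$. For given $x$ and $y$ the left hand side is non-zero for at most two pairs $(w,i)$, so (d) follows.
\end{proof}

It remains to compute local dimensions.

\begin{lem}\label{dims}
Let $\nu$ be ergodic. Suppose that $\nu$-almost every sequence is steerable, or that $p(\nu)=1/2$. Then $\mu=\pi\nu$ satisfies
\begin{equation}\label{answer}
\ld(\mu,x)=\frac{h(\nu)}{\chi_{\max}},\qquad\ud(\mu,x)=\frac{h(\nu)}{\chi_{\min}}\qquad\text{for $\mu$-almost every }x.
\end{equation}
\end{lem}

\begin{proof}
Let $\ii$ be $\nu$-typical and put $x=\pi(\ii)$ and $r_n=\|V(\ii|_n)\|$. The sequence $r_n$ decreases strictly to $0$, and Lemma \ref{maps}(c) gives
\begin{equation}\label{sandwich}
\mu(B(x,r/2))\le\nu[\ii|_n]\le\mu(B(x,mr))\qquad\text{for }r_n\le r<r_{n-1}.
\end{equation}
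By the Shannon--McMillan--Breiman theorem, $\ld(\mu,x)$ and $\ud(\mu,x)$ are therefore the lower and upper limits of $nh(\nu)/\log(1/r_n)$. We must show that the lower and upper limits of $\frac1n\log(1/r_n)$ are $\chi_{\min}$ and $\chi_{\max}$.

\emph{Step 1: all limit points lie in $[\chi_{\min},\chi_{\max}]$.}
By Lemma \ref{vectors}(b) we have $d/2\le\|V(iw)\|/\|V(w)\|\le2c$. By induction, for every word $u$ of length $k$,
\[
\|V(uw)-A_uV(w)\|\le k\,\eps(|w|)\|V(w)\|.
\]
So for fixed $k$ and all sufficiently long $w$,
\begin{equation}\label{block}
\tfrac12\min\{a_1(u),a_2(u)\}\le\frac{\|V(uw)\|}{\|V(w)\|}\le2\max\{a_1(u),a_2(u)\}.
\end{equation}
Let $\psi_k(\ii)=\sum_{l=1}^2|\log a_l(\ii|_k)+k\chi_l|$. The $L^1$ ergodic theorem gives $\int\psi_k\,d\nu=o(k)$. By Birkhoff's theorem, for each $n$ there is a residue class modulo $k$ such that the sum of $\psi_k(\sigma^t\ii)$ over the $t<n$ in that class is at most $\frac nk\int\psi_k\,d\nu+o(n)$. Cut $\ii|_n$ into blocks of length $k$ at these places. We can apply \eqref{block} to all the blocks apart from a number of letters which is bounded in terms of $k$. This yields
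\[
\chi_{\min}-\delta_k-o(1)\le\tfrac1n\log(1/r_n)\le\chi_{\max}+\delta_k+o(1),
\]
where $\delta_k=\frac1k(\log2+\int\psi_k\,d\nu)$. Letting $k\to\infty$ completes the step, and also the proof when $p(\nu)=1/2$.

\emph{Step 2: if $\ii$ is steerable then $\chi_1$ and $\chi_2$ are limit points.}
Let $j$ be large and odd, and write $n=n_j$. There are $j\ell_j\le s<t\le(j+1)\ell_j$ with $\Delta(i_{s+1}\dots i_t)\ge b_j$. Take any word $u$ with $|u|\le N_j-n$ and put
\[
y_k=v(i_{k+1}\dots i_nu)\qquad(0\le k\le t).
\]
The words appearing here have lengths between $\ell_j>N_{j-1}$ and $N_j$. Hence $y_t$ is a value of $\Gamma_j$, and $y_k=\Gamma_j(A_{i_{k+1}}y_{k+1})$ for $k<t$.

Consider the ratio $x_1/x_2\in[0,\infty]$ of the coordinates of a vector. It is at least $\eps_j$ for every value of $\Gamma_j$, and $\Gamma_j$ never decreases it. The matrix $A_i$ multiplies it by $(c/d)^{\Delta(i)}$. So for the vector $A_{i_{s+1}}y_{s+1}$ the ratio is at least $\eps_j(c/d)^{b_j}\ge1/\eps_j$, and $y_s$ is therefore horizontal. Since $\Gamma_j$ fixes horizontal vectors,
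\[
v(\ii|_n\,u)=y_0=a_1(\ii|_s)\,y_s.
\]

Taking $u=\emptyset$ gives $r_n\ge(d/2)^{2\ell_j}a_1(\ii|_s)$. In the other direction, $\|y_s\|\le2(2c)^{|u|}$. By \eqref{tail}, the words with $|u|\le N_j-n$ thus contribute at most $4a_1(\ii|_s)$ to $r_n$. The longer words contribute at most
\[
2\cdot2^{-(K-1)n}\le2d^{\,n}\le2a_1(\ii|_s).
\]
Since $\ell_j/n_j\to0$ and $s/n_j\to1$, we conclude that $\frac1{n_j}\log(1/r_{n_j})\to\chi_1$ along odd $j$. Exchanging the coordinates gives the limit $\chi_2$ along even $j$.
\end{proof}

\subsection{A family of counterexamples}

We can now answer Question \ref{question}. The split binomial sum is what determines the regularity of the examples.

\begin{thm}\label{bernoulli}
Let $\gamma\ge0$. There is a strongly separated IFS $\{S_i\}_{i\in\I}$ of $C^1$ diffeomorphisms of $\R^2$, of class $C^{1,\omega_\gamma}$ if $\gamma>0$, such that $DS_i=A_i$ on the attractor and the following holds. For every probability vector $(p_i)$ with positive entries such that $p=\sum_{i\in\I_+}p_i$ satisfies
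\begin{equation}\label{range}
2\gamma\left|\log\frac p{1-p}\right|<\log\frac cd,
\end{equation}
the stationary measure $\mu$ satisfies, at $\mu$-almost every $x$,
\[
\ld(\mu,x)=\frac{-\sum_ip_i\log p_i}{\chi_{\max}},\qquad
\ud(\mu,x)=\frac{-\sum_ip_i\log p_i}{\chi_{\min}}.
\]
In particular, $\mu$ is exact dimensional only when $p=1/2$.
\end{thm}

For $\gamma=0$ condition \eqref{range} always holds, so one $C^1$ system works for all probability vectors at once.

\begin{proof}
Take the schedule $\ell_j=N_{j-1}+1$, $\eps_j=\eps_*j^{-1}N_j^{-\gamma}$, and the IFS of Lemma \ref{maps}. Part (d) of that lemma gives the stated regularity. By Lemma \ref{dims} it is enough to show that almost every sequence is steerable when $p\ne1/2$.

Since $\ell_j\ge j!$, we have $\log j=o(\log\ell_j)$ and $\log N_j\sim\log\ell_j$. Hence
\[
b_j=\left(\frac{2\gamma}{\log(c/d)}+o(1)\right)\log\ell_j .
\]
With $\theta$ as in Theorem \ref{binomial}, this gives $\theta^{b_j}=\ell_j^{-\rho+o(1)}$, where $\rho=2\gamma|\log\theta|/\log(c/d)$. By \eqref{range}, $\rho<1$.

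Theorem \ref{binomial} provides $k_j=O(\log\ell_j)$ such that a random word $u$ of length $k_j$ satisfies each of $\Delta(u)\ge b_j$ and $\Delta(u)\le-b_j$ with probability at least $\ell_j^{-\rho+o(1)}$. The window $W_j$ contains $\lfloor\ell_j/k_j\rfloor$ disjoint blocks of this length, and they are independent. The probability that none of them is as required is at most $\exp(-\ell_j^{1-\rho+o(1)})$. This is summable, so the Borel--Cantelli lemma completes the proof.
\end{proof}

\subsection{Counterexamples for every non-H\"older modulus}

For a Bernoulli measure the available heights are only logarithmic in the length of the window. A small change to the measure allows heights which are almost linear.

\begin{thm}\label{anymodulus}
Let $\omega$ be a modulus which is not H\"older. There are a strongly separated IFS of $C^{1,\omega}$ diffeomorphisms of $\R^2$ and an ergodic measure $\nu$, with $h(\nu)>0$ and $p(\nu)\ne1/2$, for which \eqref{answer} holds. In particular, $\pi\nu$ is not exact dimensional.
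\end{thm}

\begin{proof}
For every $\alpha>0$ there are arbitrarily small $t$ with $\omega(t)\ge t^\alpha$. As $\omega$ is monotone, it follows that
\begin{equation}\label{liminf}
\liminf_{\ell\to\infty}\frac1\ell\log\frac1{\omega(a^\ell)}=0\qquad\text{for every }a\in(0,1).
\end{equation}
Fix a Bernoulli measure $\nu_0$ with positive weights and $p(\nu_0)\ne1/2$, and a small $\delta\in(0,1/2)$. We use a schedule with
\[
\eps_j=\eps_*\,\omega((d/2)^{N_j})/\omega(1),
\]
so that the IFS of Lemma \ref{maps} is of class $C^{1,\omega}$. Put $\ell_0=1$. By \eqref{liminf} with $a=(d/2)^{K(j+2)}$, we can choose the $\ell_j$ in turn so that
\[
\ell_j>N_{j-1},\qquad\ell_j\ge4^j\ell_{j-1},\qquad b_j\le\delta4^{-j}\ell_j .
\]

Start with a two-sided random sequence with independent letters distributed as for $\nu_0$. Independently of this sequence and of one another, for each $n\in\mathbb Z$ and $j\ge1$ place a marker of level $j$ at $n$ with probability $j/\ell_j$. Such a marker \emph{claims} the positions $n,\dots,n+b_j-1$. The expected number of claims on a given position is $\sum_j jb_j/\ell_j\le\delta$. At each claimed position, overwrite the letter by a fixed letter of $\I_+$ if the highest level claiming it is odd, and by a fixed letter of $\I_-$ if that level is even. Let $\nu$ be the law of the resulting sequence, restricted to positive positions.

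The measure $\nu$ is a factor of an independent identically distributed process, so it is invariant and ergodic. Each letter is changed with probability at most $\delta$. Hence $|p(\nu)-p(\nu_0)|\le\delta$ and, by Fano's inequality,
\[
h(\nu)\ge h(\nu_0)+\delta\log\delta+(1-\delta)\log(1-\delta)-\delta\log m .
\]
For small $\delta$ we therefore have $p(\nu)\ne1/2$ and $h(\nu)>0$.

The probability that the first half of $W_j$ contains no marker of level $j$ is at most $e^{-j/4}$. The probability that a marker of higher level claims some position in $W_j$ is at most
\[
\sum_{k>j}\frac k{\ell_k}(\ell_j+b_k)\le2\sum_{k>j}k4^{-k}.
\]
Both bounds are summable in $j$. So almost surely, for all large $j$, the window $W_j$ contains $b_j$ consecutive letters from $\I_+$ if $j$ is odd and from $\I_-$ if $j$ is even. Thus almost every sequence is steerable, and Lemma \ref{dims} applies.
\end{proof}

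\subsection{An example}

Take $m=2$, $\I_+=\{1\}$, $c=2^{-8}$, $d=2^{-16}$ and $\gamma=3$. The two maps given by Theorem \ref{bernoulli} have Dini continuous derivatives, and \eqref{range} reads
\[
2^{-4/3}<p_1/p_2<2^{4/3}.
\]
For $(p_1,p_2)=(2/3,1/3)$ we have $\chi_1=\frac{32}3\log2$ and $\chi_2=\frac{40}3\log2$. The stationary measure then has lower local dimension $0.0688\ldots$ and upper local dimension $0.0860\ldots$ almost everywhere. For $(p_1,p_2)=(1/2,1/2)$ the same two maps give an exact dimensional measure of dimension $1/12$.

\section{Hyperbolic measures of diffeomorphisms}

An ergodic measure of a diffeomorphism is \emph{hyperbolic} if none of its Lyapunov exponents is zero. It is \emph{physical} if the orbits of a set of points of positive volume equidistribute with respect to it. By a \emph{horseshoe} we mean a compact uniformly hyperbolic set on which the map is conjugate to a full shift. Manifolds are smooth, compact and without boundary.

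\begin{thm}[Barreira--Pesin--Schmeling \cite{BPS}]\label{bps}
Every ergodic hyperbolic measure of a $C^{1+\alpha}$ diffeomorphism, $\alpha>0$, is exact dimensional.
\end{thm}

All the diffeomorphisms constructed below act on Euclidean space and are the identity outside a compact set. They can therefore be transferred by a chart to any manifold of the same dimension.

\subsection{A family of horseshoes}

\begin{thm}\label{horseshoe}
Let $M$ be a manifold of dimension at least three. In each of the following cases there is a diffeomorphism $f$ of $M$ with a horseshoe carrying an ergodic measure $\hat\mu$ of positive entropy such that $\ld(\hat\mu,x)<\ud(\hat\mu,x)$ for $\hat\mu$-almost every $x$.
\begin{enumerate}
\item[(a)] The map $f$ is $C^{1,\omega}$, where $\omega$ is any given modulus which is not H\"older.
\item[(b)] The map $f$ is $C^{1,\omega_\gamma}$, where $\gamma>0$ is given, and $\hat\mu$ is the measure of maximal entropy of the horseshoe.
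\item[(c)] The manifold has dimension three, $f$ is $C^1$, and $\hat\mu$ is both the measure of maximal entropy of the horseshoe and a physical measure.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\{S_i\}$ be an IFS from Lemma \ref{maps} and let $\nu$ be an ergodic measure satisfying the hypothesis of Lemma \ref{dims}. Put $k=\dim M-2$. Choose a closed ball $J\subset\R^k$, disjoint closed balls $J_1,\dots,J_m\subset J$ of equal size, and homotheties $T_i:J_i\to J$ of ratio $\kappa>1$.

The affine maps $(x,y)\mapsto(A_ix+t_i,T_iy)$ preserve orientation. They are defined on the disjoint compact convex sets $\overline U\times J_i$, and their images are disjoint by Lemma \ref{maps}(a). By the disc theorem \cite{Palais}, they extend to a single compactly supported $C^\infty$ diffeomorphism $f_0$ of $\R^2\times\R^k$.

Take smooth functions $\zeta_i:\R^k\to[0,1]$ with disjoint compact supports and $\zeta_i=1$ on $J_i$, and put
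\[
f(x,y)=f_0\Big(x+\sum_{i\in\I}\zeta_i(y)A_i^{-1}g_i(x),\;y\Big).
\]
Since $\|A_i^{-1}Dg_i\|\le1/2$, this is a compactly supported $C^1$ diffeomorphism. It is $C^{1,\omega}$ whenever the $S_i$ are, and
\[
f(x,y)=(S_i(x),T_iy)\qquad\text{on }\overline U\times J_i .
\]

Let $\pi'$ be the coding map of the IFS $\{T_i^{-1}\}$ and $E$ its attractor. The map
\[
\ii\mapsto\big(\pi(i_1i_2\dots),\ \pi'(i_0i_{-1}\dots)\big)
\]
conjugates $\sigma^{-1}$ on $\I^{\mathbb Z}$ to $f$ on $F\times E$. On this set $Df$ takes the values $A_i\oplus\kappa I$, so $F\times E$ is a horseshoe. Let $\hat\mu$ be the image of the natural extension $\hat\nu$ of $\nu$.

We use the Shannon--McMillan--Breiman theorem in its two-sided form: almost everywhere,
\[
-\log\hat\nu[i_{-n'}\dots i_n]=(n+n')(h(\nu)+o(1))\qquad\text{as }n,n'\to\infty.
\]
(Breiman's proof gives this when the ergodic theorem is applied to both $\sigma$ and $\sigma^{-1}$.) As in \eqref{sandwich}, such a cylinder lies between two balls of radius comparable to $r$ when $r_n\le r<r_{n-1}$ and $n'=\lfloor\log(1/r)/\log\kappa\rfloor$. The limits found in the proof of Lemma \ref{dims} now show that, almost everywhere,
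\[
\ld(\hat\mu,\cdot)=\frac{h(\nu)}{\log\kappa}+\frac{h(\nu)}{\chi_{\max}},\qquad
\ud(\hat\mu,\cdot)=\frac{h(\nu)}{\log\kappa}+\frac{h(\nu)}{\chi_{\min}} .
\]

For (a), use the IFS and measure of Theorem \ref{anymodulus}. For (b), use Theorem \ref{bernoulli} with $m=3$, $\I_+=\{1,2\}$, equal weights, and $c/d>4^\gamma$.

For (c), use Theorem \ref{bernoulli} with $\gamma=0$, $m=4$, $\I_+=\{1,2,3\}$ and equal weights. Bowen \cite{Bowen} constructed a $C^1$ expanding map with two increasing branches, from disjoint subintervals of an interval $J$ onto $J$, whose invariant Cantor set $E'$ has positive length. In his construction all intervals of a given level have the same length, and normalised Lebesgue measure on $E'$ is the Bernoulli measure with equal weights.

Let $J_1,\dots,J_4$ be the intervals of the second level. Write the second iterate of Bowen's map on $J_i$ as $T_i\circ\tau$, where $T_i$ is as above and $\tau$ is a compactly supported $C^1$ diffeomorphism of $\R$ preserving each $J_i$. Precompose $f$ with the $C^1$ diffeomorphism
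\[
(x,y)\mapsto\big(x,\ y+\zeta(x)(\tau(y)-y)\big),
\]
where $\zeta:\R^2\to[0,1]$ is smooth, compactly supported and equal to $1$ on $\overline U$.

The new map has the horseshoe $F\times E'$. Its measure of maximal entropy $\hat\mu$ is the product of the stationary measure and normalised Lebesgue measure on $E'$. By the Lebesgue density theorem, its local dimensions are almost everywhere $1+\log4/\chi_{\max}$ and $1+\log4/\chi_{\min}$. The sets $\overline U\times\{y\}$ with $y\in E'$ are uniformly contracted under iteration, so Lebesgue almost every point of $U\times E'$ equidistributes with respect to $\hat\mu$.
\end{proof}

Combining part (a) with Theorem \ref{bps} identifies the exact threshold.

\begin{cor}\label{sharp}
Let $M$ be a manifold of dimension at least three and let $\omega$ be a modulus. Every ergodic hyperbolic measure of every $C^{1,\omega}$ diffeomorphism of $M$ is exact dimensional if and only if $\omega$ is H\"older.
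\end{cor}

\subsection{A counterexample on surfaces}

Young \cite{Young} proved that an ergodic measure of a $C^2$ surface diffeomorphism, with entropy $h$ and exponents $\lambda_1>0>\lambda_2$, has local dimension $h(1/\lambda_1-1/\lambda_2)$ almost everywhere. On a surface there is no room for two contracting directions in a saddle, so we exchange the contracting direction with the expanding one instead. Write $R_\phi$ for rotation through the angle $\phi$. If $H$ is diagonal with determinant one, then $R_{\pi/2}HR_{\pi/2}^{-1}$ is $H$ with its entries exchanged, and hence
\begin{equation}\label{swap}
(HR_{\pi/2})^2=-I .
\end{equation}

\begin{thm}\label{surface}
There is a compactly supported, area-preserving $C^1$ diffeomorphism $f$ of $\R^2$ with a compactly supported ergodic measure $\mu$ of zero entropy, whose Lyapunov exponents are $\pm\lambda\ne0$, such that
\[
\ld(\mu,x)=0\qquad\text{and}\qquad\ud(\mu,x)\ge1
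\]
at every point $x$ of the support of $\mu$.
\end{thm}

\begin{proof}
In this proof we use the Euclidean norm. Fix a smooth function $\eta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. The \emph{twist} with centre $z$, radius $r$ and angle $\phi$ is the map
\[
x\mapsto z+R_{\phi\,\eta(\|x-z\|/r)}(x-z).
\]
It is a smooth area-preserving diffeomorphism, equal to a rotation on $B(z,r/2)$ and to the identity outside $B(z,r)$. Its derivative is within $C|\phi|$ of $I$, where $C$ is an absolute constant.

\emph{The induction.} For $j\ge0$ we construct a compactly supported, smooth, area-preserving diffeomorphism $f_j$ and a point $z_j$ of least period $q_j$, with orbit $O_j$, such that:
\begin{enumerate}
\item[(i)] $f_j$ is affine near each point of $O_j$;
\item[(ii)] $Df_j^{q_j}(z_j)=H_j=\operatorname{diag}(\Lambda_j,1/\Lambda_j)$ with $\Lambda_j>1$;
\item[(iii)] there are $2^j$ points of $O_j$, called \emph{pivots}, with the following property. For every $\phi$, if the derivative at each pivot is multiplied on the right by $R_{\phi/2^j}$, then the product of the derivatives around the orbit, starting from $z_j$, becomes $H_jR_\phi$.
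\end{enumerate}
Let $f_0$ be the time-one map of a compactly supported Hamiltonian flow, chosen so that $f_0=\operatorname{diag}(2,1/2)$ near $z_0=0$. The fixed point is its only pivot.

Suppose that $f_j$ has been constructed. Let $s_j$ be the least distance between distinct points of $O_j$, with $s_0=1$. Choose
\[
0<\rho_j\le\min\{s_j/10,\ e^{-q_j},\ \rho_{j-1}/2\}\qquad(\text{where }\rho_{-1}=1)
\]
so small that $f_j$ is affine on each ball $B(z,\rho_j)$, $z\in O_j$. Let $m_j=4k+1$ be a large integer, to be fixed shortly, and define $\phi\in(0,\pi/2)$ by
\[
(\Lambda_j+1/\Lambda_j)\cos\phi=2\cos(2\pi k/m_j).
\]
The left hand side is the trace of $L=H_jR_\phi$, so $L$ is conjugate to a rotation of order $m_j$. As $m_j\to\infty$, $L$ tends to the elliptic matrix $H_jR_{\pi/2}$. The conjugating matrix and its inverse can therefore be bounded independently of $m_j$.

Let $\Phi$ be the composition of the twists of radius $\rho_j$ and angle $\phi/2^j$ centred at the pivots, and put $\tilde f=f_j\circ\Phi$. This map is affine on each ball $B(z,\rho_j/2)$, $z\in O_j$. By (iii), its return map near $z_j$ has linear part $L$. Choose $z_{j+1}\ne z_j$, independently of $m_j$, so close to $z_j$ that $\|\tilde f^n(z_{j+1})-\tilde f^n(z_j)\|\le\rho_j/4$ for all $n$.

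The $\tilde f$-orbit $O_{j+1}$ of $z_{j+1}$ has least period $q_{j+1}=m_jq_j$ and makes $m_j$ \emph{laps} of $O_j$. Near each point of $O_j$ it is an affine image of a regular $m_j$-gon, under a map whose inverse is bounded independently of $m_j$. Hence $s_{j+1}\ge c_j/m_j$ for some $c_j>0$ which does not depend on $m_j$. We now fix $m_j$ so large that
\begin{equation}\label{choice}
m_j\ge4^{j+2}\qquad\text{and}\qquad s_{j+1}\ge q_{j+1}^{-1-1/(j+1)}.
\end{equation}

Let $\Psi$ be a composition of twists centred at those points of $O_{j+1}$ which lie next to pivots. Their radii are so small that their supports are disjoint and lie in the balls $B(z,\rho_j/2)$. Their angle is $(\pi/2-\phi)/2^j$ in the first $2^{j+2}$ laps and $-\phi/2^j$ in the remaining laps, which we call \emph{ordinary}. Put $f_{j+1}=\tilde f\circ\Psi$. This map has the periodic orbit $O_{j+1}$ and satisfies (i).

Along an ordinary lap the derivatives of $f_{j+1}$ are exactly those of $f_j$ along $O_j$. By (iii), the product of the derivatives along each of the first $2^{j+2}$ laps is $H_jR_{\pi/2}$. So \eqref{swap} gives (ii), with
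\[
H_{j+1}=H_j^{\,m_j-2^{j+2}}.
\]
Take as new pivots the starting points of the laps numbered $1,3,\dots,2^{j+2}-1$. Then (iii) holds because $(-R_{\phi'/2^{j+1}})^{2^{j+1}}=R_{\phi'}$ for every $\phi'$. This completes the induction.

\emph{The limit.} The map $\Phi\circ\Psi$ preserves each ball $B(z,\rho_j)$, $z\in O_j$, and is the identity elsewhere. Since $Df_j$ is constant on each of these balls,
\[
\|Df_{j+1}-Df_j\|_\infty\le C'2^{-j}\|Df_j\|_\infty
\]
with $C'$ absolute. All the $f_j$ are the identity outside one compact set, so they converge in the $C^1$ topology to a map $f$ with $\det Df=1$. A proper local diffeomorphism of the plane is a diffeomorphism, so $f$ is one.

Let $\Omega=\varprojlim\mathbb Z/q_j\mathbb Z$, and write its elements as $\xi=(\xi_j)$ with $0\le\xi_j<q_j$. The points $f_j^{\xi_j}(z_j)$ converge to a point $P(\xi)$, and $\|f_j^{\xi_j}(z_j)-P(\xi)\|\le\rho_j/2$. The map $P$ is continuous and $f(P(\xi))=P(\xi+1)$. The image $\mu$ of Haar measure is therefore ergodic, has zero entropy, and has support $P(\Omega)$.

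\emph{Local dimensions.} If $\xi_j=\xi'_j$ then $\|P(\xi)-P(\xi')\|\le\rho_j$. Otherwise $\|P(\xi)-P(\xi')\|>s_j/2$. Thus, for every $x\in P(\Omega)$,
\[
\mu(B(x,s_j/2))\le1/q_j\le\mu(B(x,\rho_j)).
\]
The right hand inequality and $\rho_j\le e^{-q_j}$ give $\ld(\mu,x)=0$. The left hand inequality and \eqref{choice} give $\ud(\mu,x)\ge1$.

\emph{Lyapunov exponents.} Since $\det Df=1$, the exponents are $\pm\lambda$ for some $\lambda\ge0$. The proportion of laps of $O_{j+1}$ which are not ordinary is $\delta_j=2^{j+2}/m_j\le2^{-j-2}$. By the Borel--Cantelli lemma, for almost every $\xi$ and all large $j$, the index $\xi_{i+1}$ belongs to an ordinary lap for every $i\ge j$.

Fix such $\xi$ and $j$, and put $x=P(\xi)$ and $k=\xi_j$. For $0\le n<q_j$, the element $\xi-k+n$ lies in the same lap as $\xi$ at every stage $i\ge j$. So the derivative of $f$ at $f^{n-k}(x)$ equals that of $f_j$ at $f_j^n(z_j)$, and $Df^{q_j}(f^{-k}x)=H_j$. A $2\times2$ matrix of determinant one has the same norm as its inverse, so
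\[
\Lambda_j\le\|Df^{q_j-k}(x)\|\,\|Df^{-k}(x)\| .
\]
For almost every $x$ we have $\frac1n\log\|Df^{\pm n}(x)\|\to\lambda$. It follows that
\[
\lambda\ge\lim_{j\to\infty}\frac{\log\Lambda_j}{q_j}=\log2\,\prod_{j\ge0}(1-\delta_j)\ge\frac{\log2}2>0 .\qedhere
\]
\end{proof}

Theorem \ref{surface} gives no control on the modulus of continuity of $Df$, and we have not shown that the range \eqref{range} is optimal. This leaves the following.

\begin{ques}
Does Corollary \ref{sharp} hold on surfaces? Is every stationary measure of a strongly separated IFS of diffeomorphisms exact dimensional if the maps are of class $C^{1,\omega_\gamma}$ for every $\gamma>0$?
\end{ques}

\end{document}
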